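\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{array}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aut}{\textnormal{Aut}}
\newcommand{\GL}{\textnormal{GL}}
\newcommand{\PGL}{\textnormal{PGL}}
\newcommand{\PSL}{\textnormal{PSL}}
\newcommand{\PGammaL}{\textnormal{P}\Gamma\textnormal{L}}
\newcommand{\SO}{\textnormal{SO}}
\newcommand{\PG}{\textnormal{PG}}
\newcommand{\Ch}{\textnormal{Ch}}
\newcommand{\Ad}{\textnormal{Ad}}
\newcommand{\diag}{\textnormal{diag}}
\newcommand{\vol}{\textnormal{vol}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

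\begin{document}

\title{Discrete groups with few chamber orbits on affine buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd prime power $q$ we construct a building of type $\tilde{A}_2$ with links $\PG(2,q)$
and a discrete group with five orbits on its chambers. Hence the finiteness theorem of Borel and Prasad
fails for exotic affine buildings. We also give infinite families of type $\tilde{C}_2$, and a local
condition that bounds the order of $\tilde{A}_2$-buildings of prime order in terms of the number of orbits.
\end{abstract}

\maketitle

\section{Introduction}

Only a handful of Bruhat-Tits buildings of dimension at least $2$ admit a discrete chamber transitive group.
These groups were listed by Kantor, Liebler and Tits \cite{KLT}. Kirschmer and Nebe \cite{KN} recovered
the ones in characteristic $0$ from genera of lattice chains of class number one and found a further example.
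The scarcity persists if one allows several orbits. Borel and Prasad \cite{BP} showed that for every $c$
there are, up to equivalence, only finitely many discrete subgroups of absolutely almost simple $p$-adic groups of rank
at least $2$ with at most $c$ orbits on chambers, or even with covolume at most $c$.
Here the field and the algebraic group are both allowed to vary. The proof rests on arithmeticity and the mass formula.

In dimension $2$ there are also exotic affine buildings, which do not come from algebraic groups,
and one may ask whether this finiteness is a property of all affine buildings.
The known results point in this direction. By Timmesfeld \cite{Tim}, an $\tilde{A}_2$-building with links $\PG(2,q)$
admits a discrete, type preserving, chamber transitive group only if $q=2$ or $8$ (see \cite{Ronan}, \cite{Kantor}
for the examples, and \cite{STM} for type $\tilde{C}_2$).
Discrete cocompact groups on $\tilde{A}_2$-buildings of unbounded order are constructed in
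\cite{CMSZ}, \cite{Essert}, \cite{Witzel}, \cite{Radu} and \cite{Loue}.
These constructions use Singer groups, and the number of chamber orbits tends to infinity with $q$.

This paper shows that the answer is negative. For every odd prime power $q$ we construct an
$\tilde{A}_2$-building with links $\PG(2,q)$ and a discrete cocompact group $\Gamma_q$ whose vertex stabilizers are
$\GL_2(q)$ and $\PGL_2(q)$. The Euler characteristic of $\Gamma_q$ is $2$ for all $q$, and its normalizer
is a discrete group with five orbits on chambers (Theorem \ref{mainA}).
The covolumes of these normalizers can be arbitrarily small.
In type $\tilde{C}_2$ we obtain four orbits with classical quadrangles as links (Theorem \ref{mainC}).
If non-classical quadrangles are allowed, two orbits suffice (Proposition \ref{payne}).
This last family is a finite extension of groups found by Essert \cite{Essert}.

Like most earlier exotic examples, the buildings are universal covers of finite complexes of groups.
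The difficulty is that a large group of collineations has small orbits next to its generic ones,
and each large stabilizer at one vertex has to be matched at the neighbouring vertices.
In Section \ref{secA} this process closes up because, at certain edges, a torus acts with weight $a$
when seen from one end and with weight $a^{-1}$ when seen from the other.
Some mismatch of this kind is necessary, at least in prime order:
if the two ends of every edge define the same projective line, then the order is bounded in terms of the number
of chamber orbits (Theorem \ref{finite}). The proof of this uses no arithmetic.
Section \ref{sectable} contains a table of the examples and the cases that remain open.

\section{Discrete groups on affine buildings of dimension two}

All buildings are thick and locally finite. Let $\calB$ be an affine building of dimension $2$.
Its chambers are triangles and its vertex links are generalized polygons, which we view as bipartite graphs.
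The set of chambers containing an edge $\eps$ is denoted by $\Ch(\eps)$.
We call $\calB$ \emph{exotic} if it is not the Bruhat-Tits building of a simple algebraic group over a local field.

A \emph{lattice} on $\calB$ is a subgroup $\Gamma \leq \Aut(\calB)$ with finite stabilizers and finitely many orbits on chambers.
Its covolume and its Euler characteristic are
$$ \vol(\Gamma) := \sum_{C} \frac{1}{|\Gamma_C|}, \qquad \chi(\Gamma) := \sum_{\sigma} \frac{(-1)^{\dim \sigma}}{|\Gamma_\sigma|}, $$
where $C$ and $\sigma$ run through representatives of the orbits on chambers and on simplices, respectively.

\begin{lemma}\label{normalizer}
The normalizer $N$ of a lattice $\Gamma$ in $\Aut(\calB)$ is a lattice.
\end{lemma}

\begin{proof}
Let $D$ be a finite union of chambers that contains a chamber from every $\Gamma$-orbit and is fixed pointwise
only by $1\in\Gamma$. Let $S$ be a finite generating set of $\Gamma$.
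If $n\in N$ fixes $D \cup SD$ pointwise, then $n\gamma n^{-1}$ and $\gamma$ agree on $D$ for all $\gamma \in S$.
So $n$ centralizes $\Gamma$ and fixes $\Gamma D = \calB$. Hence $N$ has finite stabilizers.
\end{proof}

\subsection{Gluing local actions}

Let $Y$ be a finite connected complex of triangles. We assume that the vertices have types $0,1,2$ and that
every triangle has one vertex of each type. Two vertices may be joined by several edges.
Let $(m_0,m_1,m_2)$ be $(3,3,3)$ or $(4,2,4)$.

\begin{definition}\label{datum}
A \emph{gluing datum} on $Y$ consists of finite groups $G_\sigma$ for the cells $\sigma$ of $Y$,
monomorphisms $j_{\sigma\rho}\colon G_\rho \to G_\sigma$ for the proper faces $\sigma$ of $\rho$, and the following data
for every vertex $v$, say of type $i$.
\begin{enumerate}
\item A finite thick generalized $m_i$-gon $\Lambda_v$ on which $G_v$ acts by collineations.
\item A system of representatives $x_{v\eps}$ of the orbits on the points and lines of $\Lambda_v$,
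indexed by the edges $\eps$ at $v$, such that $x_{v\eps}$ has stabilizer $j_{v\eps}(G_\eps)$.
\item A system of representatives $f_{v\tau}$ of the orbits on the flags of $\Lambda_v$,
indexed by the triangles $\tau$ at $v$, such that $f_{v\tau}$ has stabilizer $j_{v\tau}(G_\tau)$.
\item For all $v\subset\eps\subset\tau$ an element $g=g_{v\eps\tau} \in G_v$ such that
$$x_{v\eps} \in g f_{v\tau} \quad\mbox{ and }\quad j_{v\eps}\circ j_{\eps\tau} = \Ad(g)\circ j_{v\tau}.$$
\end{enumerate}
\end{definition}

The next statement is the standard tool for constructing exotic buildings, compare \cite{Essert}.

\begin{prop}\label{glue}
Given a gluing datum in which some $G_v$ acts faithfully on $\Lambda_v$, there is a building $\calB$ of type $\tilde{A}_2$
(respectively $\tilde{C}_2$) with a type preserving lattice $\Gamma$ such that the following hold.
\begin{itemize}
\item[(a)] $\Gamma\backslash\calB = Y$ and the simplices over $\sigma$ have stabilizer isomorphic to $G_\sigma$.
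\item[(b)] Let $C$ be a chamber over $\tau$. One can identify $\Gamma_C$ with $G_\tau$, and the links of the three vertices of $C$
with the polygons $\Lambda_v$, so that $C$ becomes $f_{v\tau}$ and $\Gamma_C$ acts through $j_{v\tau}$.
\item[(c)] Every automorphism of the datum lifts to an automorphism of $\calB$ that normalizes $\Gamma$.
If it fixes $v$, then some lift fixes a vertex over $v$ and acts on its link as the given automorphism acts on $\Lambda_v$.
\end{itemize}
\end{prop}

\begin{proof}
The groups $G_\sigma$, the maps $j$ and the elements $g$ form a complex of groups in the sense of
\cite[Chapter III.$\mathcal{C}$]{BH}, since the cocycle condition is empty in dimension $2$.
In the link of the local development at $v$, the edge $h\,j_{v\tau}(G_\tau)$ contains the vertex
$hg_{v\eps\tau}^{-1}\,j_{v\eps}(G_\eps)$. By (2), (3) and (4) this link is $\Lambda_v$.
Give each triangle the Euclidean metric with angles $\pi/m_i$. Then all these links have girth $2\pi$ and diameter $\pi$.
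By \cite[III.$\mathcal{C}$.4.17]{BH} the complex of groups is developable and its simply connected development $\calB$ is CAT(0).
By \cite[Theorem 7.3]{CL}, a two-dimensional piecewise Euclidean CAT(0) complex in which every edge lies in at least three faces and every
vertex link is connected of diameter $\pi$ is a Euclidean building. Its type is read off from the links.
The fundamental group $\Gamma$ satisfies (a) and (b) by the construction of the development.
It acts faithfully because some $G_v$ does.
Part (c) holds since an isomorphism of complexes of groups induces an equivariant isomorphism of their
simply connected developments \cite[III.$\mathcal{C}$.3]{BH}.
\end{proof}

\subsection{Projective edges}

Let $\eps$ be an edge of $\calB$ whose two vertices have link $\PG(2,q)$ or the orthogonal quadrangle $Q(4,q)$.
Each of the two links gives $\Ch(\eps)$ the structure of a projective line over $\F_q$,
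and hence defines a subgroup $\PGammaL_2(q)$ of the symmetric group on $\Ch(\eps)$.

\begin{definition}
The edge $\eps$ is \emph{projective} if these two subgroups coincide.
\end{definition}

Suppose that an automorphism fixes a chamber $C \in \Ch(\eps)$ and acts linearly on the link of one end of $\eps$.
Then it acts on the affine line $\Ch(\eps)\setminus\{C\}$ by a map $x\mapsto ax+b$.
We call $a$ its \emph{multiplier} at $(C,\eps)$, seen from that end.
Radu \cite{Radu} used the comparison of the two ends of an edge to recognize exotic $\tilde{A}_2$-buildings.
We need the following form of his criterion.

\begin{lemma}\label{exotic}
Let $q=p^e\geq 5$ be odd and let $a$ generate $\F_q^*$. If some automorphism has multiplier $a$ at $(C,\eps)$ seen from one end
and $a^{-1}$ seen from the other, then $\eps$ is not projective and $\calB$ is exotic.
\end{lemma}

\begin{proof}
The multiplier is determined up to Galois conjugacy by the conjugation action on the group of translations of $\Ch(\eps)\setminus\{C\}$.
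If $\eps$ were projective, this group would be the same for both ends, so $q-1$ would divide $p^i+1$ for some $0\leq i<e$.
This is impossible for $q\geq 5$.
In a Bruhat-Tits building the parahoric subgroup of $\eps$ acts on both links, and the group that it induces on $\Ch(\eps)$ contains $\PSL_2(q)$.
Both copies of $\PGammaL_2(q)$ are then the normalizer of this $\PSL_2(q)$, so $\eps$ is projective.
\end{proof}

\section{Two actions on the projective plane}\label{secplane}

Let $F=\F_q$ with $q$ odd. Consider the subgroups
$$ B:=\left\{\begin{pmatrix} a&b\\0&d\end{pmatrix}\right\} \ \geq\
   A:=\left\{\begin{pmatrix} a&b\\0&1\end{pmatrix}\right\} \ \geq\
   T:=\left\{\begin{pmatrix} a&0\\0&1\end{pmatrix}\right\} $$
of $\GL_2(q)$. We identify $A$ and $T$ with their isomorphic images in $\PGL_2(q)$. The map
$$\theta\colon \GL_2(q)\to\GL_2(q),\quad g\mapsto \det(g)^{-1}g$$
is an automorphism of order $2$. It preserves $B$, and $\theta(A)$ is the subgroup of $B$ defined by $a=1$.

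\subsection{The stabilizer of an antiflag}

The group $\GL_2(q)$ acts faithfully on the projective closure of the affine plane $F^2=\{xe_1+ye_2\}$.
Let $o$ be the origin and $\ell_\infty$ the line at infinity. Let $\ell_0$ and $\ell_1$ be the lines $y=0$ and $y=1$,
and let $\omega$ be their common point at infinity.

\begin{lemma}\label{GL2}
The orbits of $\GL_2(q)$ have the following representatives and stabilizers.
$$\begin{array}{c|cccccc}
\mbox{point or line} & o & \omega & e_1 & \ell_\infty & \ell_0 & \ell_1 \\ \hline
\mbox{stabilizer} & \GL_2(q) & B & \theta(A) & \GL_2(q) & B & A
\end{array}$$
$$\begin{array}{c|cccccc}
\mbox{flag} & (o,\ell_0) & (\omega,\ell_0) & (\omega,\ell_\infty) & (e_1,\ell_0) & (\omega,\ell_1) & (e_2,\ell_1) \\ \hline
\mbox{stabilizer} & B & B & B & \theta(A) & A & T
\end{array}$$
\end{lemma}

\begin{proof}
The first table and all stabilizers are immediate. The six flags are inequivalent, and the lengths of their orbits add up to
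$$3(q+1)+2(q^2-1)+q(q^2-1) = (q+1)(q^2+q+1),$$
which is the number of all flags.
\end{proof}

\subsection{The stabilizer of a conic}

The group $\PGL_2(q)$ acts by conjugation on the space $V_3$ of $2\times 2$ matrices of trace $0$, and hence on the plane $\mathbb{P}(V_3)$.
It preserves the conic $\det=0$ and the associated polarity $\perp$.
The points off the conic are the involutions of $\PGL_2(q)$. Two of them are orthogonal if and only if they are distinct and commute.
They form two conjugacy classes. We call an involution \emph{split} if $-\det$ is a square and \emph{non-split} otherwise.

The centralizer $N(r)$ of an involution $r$ is dihedral, of order $2(q-1)$ in the split and $2(q+1)$ in the non-split case.
Its cyclic subgroup of index $2$ is the torus containing $r$. The remaining elements are called reflections,
and they form two conjugacy classes in $N(r)$.
Let $n$ be the point $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ of the conic,
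let $z:=\diag(-1,1)\in T$, and fix a non-split involution $z'$.

\begin{lemma}\label{conic}
The orbits of $\PGL_2(q)$ on points are represented by $n,z,z'$, and those on lines by $n^\perp,z^\perp,z'^\perp$.
In both cases the stabilizers are $A$, $N(z)$, $N(z')$. There are seven orbits on flags:
\begin{itemize}
\item $(n,n^\perp)$ with stabilizer $A$,
\item $(n,z^\perp)$ and $(z,n^\perp)$ with stabilizer $T$,
\item four orbits of flags $(r,s^\perp)$, where $r\neq s$ are commuting involutions, one orbit for each choice of the classes of $r$ and $s$.
The stabilizer is the four-group $\langle r,s\rangle$.
\end{itemize}
For fixed $s$, the two orbits of the last kind correspond to the two classes of reflections $r\in N(s)$, and similarly for fixed $r$.
\end{lemma}

\begin{proof}
The points of $n^\perp$ other than $n$ are the split involutions $z+\lambda n$ with $\lambda\in F$. The group $A$ permutes them
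transitively and $T$ is the stabilizer of $z$. Together with the polarity this gives the first three orbits.
The points of $s^\perp$ off the conic are the reflections of $N(s)$, so $N(s)$ has two orbits on them.
One orbit is split and the other one non-split, because a non-degenerate binary form represents both square classes.
\end{proof}

\section{Five orbits on buildings of type $\tilde{A}_2$}\label{secA}

\begin{theorem}\label{mainA}
Let $q=p^e$ be odd. There is a building $\calB_q$ of type $\tilde{A}_2$, all of whose vertex links are $\PG(2,q)$, and a type preserving
lattice $\Gamma_q$ on $\calB_q$ with the following properties.
\begin{itemize}
\item[(a)] The vertex stabilizers of $\Gamma_q$ are $\GL_2(q)$ and $\PGL_2(q)$. There are $26$ orbits on chambers, and
$$\vol(\Gamma_q) = \frac{2(q^2+q+1)}{(q-1)^2}, \qquad \chi(\Gamma_q)=2 .$$
\item[(b)] The normalizer $N_q$ of $\Gamma_q$ in $\Aut(\calB_q)$ is a lattice with five orbits on chambers.
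\item[(c)] If $q\geq 5$, then $\calB_q$ is exotic.
\item[(d)] If $q\geq 5$ and $e$ is odd, then $\vol(N_q)<1/e$.
\end{itemize}
\end{theorem}

We first construct the gluing datum.

\subsection{The quotient complex}

Let $Y$ be the simplicial complex with the $12$ vertices $u_i,w_i$ ($i\in\Z/6\Z$) and the $26$ triangles
$$ u_{i-1}u_iu_{i+1},\quad u_iu_{i+1}w_i,\quad u_iw_{i-1}w_i,\quad w_{i-1}w_iw_{i+1},\quad w_iw_{i+2}w_{i+4}. $$
The last two families have $6+2$ members and form an octahedron $O$.
We give $u_i$ the type $i$ and $w_i$ the type $i+2$ modulo $3$.

Put $G_{u_i}:=\GL_2(q)$ and $G_{w_i}:=\PGL_2(q)$, with the actions from Section \ref{secplane}.
The representatives $x_{v\eps}$ are assigned to the neighbours of $v$ as follows.
$$\begin{array}{c|ccc|ccc}
\mbox{neighbour of } u_i & u_{i-2} & u_{i+1} & w_{i-1} & u_{i+2} & u_{i-1} & w_i \\ \hline
x & o & \omega & e_1 & \ell_\infty & \ell_0 & \ell_1
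\end{array}$$
$$\begin{array}{c|ccc|ccc}
\mbox{neighbour of } w_i & u_{i} & w_{i+1} & w_{i-2} & u_{i+1} & w_{i-1} & w_{i+2} \\ \hline
x & n & z & z' & n^\perp & z^\perp & z'^\perp
\end{array}$$
The edges in the link of $u_i$ in $Y$ are
$$u_{i-2}u_{i-1},\ \ u_{i+1}u_{i-1},\ \ u_{i+1}u_{i+2},\ \ w_{i-1}u_{i-1},\ \ u_{i+1}w_i,\ \ w_{i-1}w_i .$$
In this order they correspond to the six flags of Lemma \ref{GL2}. The edges in the link of $w_i$ are
$$u_iu_{i+1},\ \ u_iw_{i-1},\ \ w_{i+1}u_{i+1}$$
and the four edges that join one of $w_{i+1},w_{i-2}$ to one of $w_{i-1},w_{i+2}$.
They correspond to the seven orbits of Lemma \ref{conic}. We take the flags named in these lemmas as the $f_{v\tau}$,
with a fixed choice for the last four orbits.

\subsection{The cells outside the octahedron}

The next table gives the groups $G_\sigma$ and their maps to the vertex groups, in the order in which the vertices are written.
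Here $1$ denotes the inclusion and $\iota$ the inversion of $T$.
$$\begin{array}{l|c|l}
\sigma & G_\sigma & (j_{v\sigma})_v \\ \hline
u_iu_{i+2} & \GL_2(q) & (1,1) \\
u_iu_{i+1} & B & (1,\theta) \\
u_iw_i & A & (1,1) \\
u_{i+1}w_i & A & (\theta,1) \\ \hline
u_{i-1}u_iu_{i+1} & B & (\theta,1,\theta) \\
u_iu_{i+1}w_i & A & (1,\theta,1) \\
u_iw_{i-1}w_i & T & (1,\iota,1)
\end{array}$$
By Lemmas \ref{GL2} and \ref{conic} the images are the required stabilizers.
We now define the maps $j_{\eps\tau}$ and check condition (4) of Definition \ref{datum}.
\begin{itemize}
\item For $\tau=u_{i-1}u_iu_{i+1}$ take $\theta$, $1$, $\theta$ for the edges $u_{i-1}u_i$, $u_iu_{i+1}$, $u_{i-1}u_{i+1}$.
Since $\theta^2=1$, condition (4) holds with $g=1$.
\item For $\tau=u_iu_{i+1}w_i$ take the inclusion for all three edges. Again $g=1$.
\item For $\tau=u_iw_{i-1}w_i$ take the inclusion for $u_iw_i$ and $\iota$ for $u_iw_{i-1}$.
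Condition (4) holds with $g=1$, except for the edge $u_iw_{i-1}$ at the vertex $u_i$.
There we use $g=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Indeed $e_1\in g(e_2,\ell_1)$ and
$$\theta(\diag(a^{-1},1)) = \diag(1,a) = g\,\diag(a,1)\,g^{-1}.$$
The third edge $w_{i-1}w_i$ belongs to $O$ and is treated next.
\end{itemize}

\subsection{The octahedron}

For a triangle $\tau$ of $O$ let $G_\tau$ be the four-group whose three involutions $t_\eps$ are indexed by the edges $\eps$ of $\tau$.
If $v$ is a vertex of $\tau$ and $f_{v\tau}=(r,s^\perp)$, then the two edges of $\tau$ at $v$ correspond to $r$ and to $s^\perp$.
Let $j_{v\tau}$ map their involutions to $r$ and to $s$, respectively.

Now let $\eps=vv'$ be an edge of $O$. By the table of neighbours, $x_{v\eps}$ and $x_{v'\eps}$ are $r$ and $r^\perp$ in some order,
where $r=z$ if $\eps=w_iw_{i+1}$ and $r=z'$ if $\eps=w_iw_{i+2}$.
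For each triangle $\tau \supset \eps$ of $Y$ we move $f_{v\tau}$ to a flag containing $x_{v\eps}$ and conjugate $j_{v\tau}$ accordingly.
This gives an embedding $k_\tau\colon G_\tau\to N(r)$. In the same way the vertex $v'$ gives $k'_\tau\colon G_\tau\to N(r)$.

\begin{lemma}\label{dihedral}
There is an automorphism $\varphi$ of $N(r)$ such that $\varphi\circ k_\tau$ is conjugate to $k'_\tau$ under $N(r)$ for all triangles $\tau\supset\eps$.
\end{lemma}

\begin{proof}
Let $\tau_1,\tau_2$ be the two triangles of $O$ at $\eps$. Denote the other edges of $\tau_m$ by $\eps_m\ni v$ and $\eps'_m\ni v'$.
Both $k_{\tau_m}$ and $k'_{\tau_m}$ map $t_\eps$ to the central involution $r$, and the other two involutions to reflections.
So each of them is determined up to conjugacy by the class of the image of $t_{\eps_m}$.

By Lemma \ref{conic}, the two reflections $k_{\tau_m}(t_{\eps_m})$ ($m=1,2$) lie in different classes,
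and so do the two reflections $k'_{\tau_m}(t_{\eps'_m})$.
Multiplication by $r$ permutes the two classes, and $t_{\eps_m}=t_\eps t_{\eps'_m}$.
Hence the two reflections $k'_{\tau_m}(t_{\eps_m})$ lie in different classes as well.
Therefore the claim holds for $\tau_1$ and $\tau_2$ as soon as $\varphi$ preserves the torus and maps
$k_{\tau_1}(t_{\eps_1})$ to $k'_{\tau_1}(t_{\eps_1})$.
Every automorphism of the torus has an extension with this property.

If $r=z'$ there is no further triangle, and we extend the identity. If $r=z$ there is one further triangle $\tau$.
For it, $k_\tau$ and $k'_\tau$ are isomorphisms onto the torus $T$, and we extend $k'_\tau\circ k_\tau^{-1}$, which is $1$ or $\iota$.
\end{proof}

Put $G_\eps:=N(r)$, $j_{v\eps}:=1$, $j_{v'\eps}:=\varphi$ and $j_{\eps\tau}:=k_\tau$.
Condition (4) holds at $v$ by construction and at $v'$ by Lemma \ref{dihedral}. This completes the gluing datum.

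The shift $i\mapsto i+1$ generates a group of order $6$ that acts freely on the vertices and on the edges of $Y$.
We make the above choices for $w_0w_1$ and $w_0w_2$ and transport them to the other edges.
Then the shift is an automorphism of the datum. It acts on the four-groups by permuting the symbols $t_\eps$.

\subsection{Proof of Theorem \ref{mainA}}

Let $\calB_q$ and $\Gamma_q$ be given by Proposition \ref{glue}.

(a) The covolume is
$$\frac{6}{q(q-1)^2}+\frac{6}{q(q-1)}+\frac{6}{q-1}+\frac{8}{4} = \frac{2(q^2+q+1)}{(q-1)^2}.$$
An edge lies in $q+1$ chambers and a vertex in $(q+1)(q^2+q+1)$ chambers. Hence
$$\frac{\chi(\Gamma_q)}{\vol(\Gamma_q)} = 1-\frac{3}{q+1}+\frac{3}{(q+1)(q^2+q+1)} = \frac{(q-1)^2}{q^2+q+1}.$$

(b) The group $N_q$ is a lattice by Lemma \ref{normalizer}, and it contains a lift of the shift.
The shift is transitive on each of the five families of triangles of $Y$.
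The families are not fused by $N_q$, since they are distinguished by the orders of the groups at their vertices and edges.

(c) Let $C$ be a chamber over $u_0u_1u_2$ and let $\eps$ be its edge over $u_0u_1$. Consider $t=\diag(a,1)\in B$, where $a$ generates $F^*$.
At $u_1$ the chamber is $(\omega,\ell_0)$ and the edge is $\ell_0$. The element $t$ acts on the other points of $\ell_0$ by $x\mapsto ax$.
At $u_0$ the chamber is $(\omega,\ell_\infty)$ and the edge is $\omega$. Here $t$ acts as $\theta(t)=\diag(1,a^{-1})$, so it permutes
the other lines through $\omega$ by $y\mapsto a^{-1}y$. Now apply Lemma \ref{exotic}.

(d) As $e$ is odd, an involution of $\PGL_2(p)$ is split over $\F_p$ if and only if it is split over $F$.
So the representatives chosen for $\F_p$ are also representatives for $F$.
We carry out the construction over $\F_p$ and use the same representatives and the same elements $g$ over $F$.
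Each $\varphi$ extends to $F$: it is the identity or the inversion on the torus, and it maps one given
$\F_p$-rational reflection to another. The identities (4) remain true. For the four-groups nothing changes,
and for $B$, $A$ and $T$ they are given by formulas valid over any field.
The Frobenius map is then an automorphism of the datum that acts trivially on $Y$.
It has a lift in $N_q$ that fixes a vertex over $u_0$ and induces a field automorphism of order $e$ on its link,
whereas the stabilizer in $\Gamma_q$ acts linearly. Since the orbit of $u_0$ under the shift has length $6$,
we get $[N_q:\Gamma_q]\geq 6e$. Finally $\vol(\Gamma_q)<6$ for $q\geq 5$. \qed

\begin{corollary}
There are infinitely many pairwise non-isomorphic buildings of type $\tilde{A}_2$ with Desarguesian links that admit a
discrete group with five orbits on chambers. The covolumes of lattices on such buildings have infimum $0$.
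\end{corollary}

\begin{remark}
The groups $\Gamma_q$ have property (T) \cite{Pansu}, and their non-trivial normal subgroups have finite index \cite{BFL}.
For $q\geq 5$ all their finite dimensional linear representations have finite image, by \cite{BCL} and part (c).
\end{remark}

\section{Few orbits on buildings of type $\tilde{C}_2$}

\subsection{Orthogonal quadrangles}

Let $q$ be odd, let $V_2$ be an anisotropic quadratic plane over $F$ and put $V:=V_3\perp V_2$.
The totally singular subspaces of $V$ form the quadrangle $Q(4,q)$. The group
$$G:=\SO(V_3)\times\SO(V_2)\cong \PGL_2(q)\times C_{q+1}$$
acts faithfully on it.

\begin{lemma}\label{quadrangle}
There is a path $x_0,L_0,x_+,L_1,x_-$ in $Q(4,q)$ whose points, lines and flags represent the $G$-orbits. The stabilizers are as follows.
$$\begin{array}{ccccc}
x_0 & L_0 & x_+ & L_1 & x_- \\ \hline
A\times C_{q+1} & A & N(z) & C_{q+1} & N(z')
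\end{array}$$
$$\begin{array}{cccc}
(x_0,L_0) & (x_+,L_0) & (x_+,L_1) & (x_-,L_1) \\ \hline
A & T & C_2 & C_2
\end{array}$$
The group $T$ is the torus of $N(z)$ and acts faithfully on the lines through $x_+$.
\end{lemma}

\begin{proof}
The group $\SO(V_2)$ acts regularly on the vectors of $V_2$ of any given non-zero norm.
A singular point either lies on the conic in $V_3$, or it is $\langle y+y'\rangle$ with non-singular $y\in V_3$ and $y'\in V_2$.
In the second case its orbit is determined by the class of the involution $y$, and its stabilizer projects isomorphically onto $N(y)$.
This gives the three orbits on points.

The lines through $x_0:=\langle n\rangle$ are the spaces $\langle n,z+y'\rangle$ with $z+y'$ singular, and $\SO(V_2)$ permutes them regularly.
The group $A$ fixes each of them and acts on the points $\langle z+y'+\lambda n\rangle$ as the affine group in $\lambda$.
This gives $L_0$ and the first two flags.

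A line that does not meet $V_3$ is the graph of a linear map $V_2\to V_3$ that changes the sign of the quadratic form.
By Witt's theorem $\SO(V_3)$ acts regularly on these lines.
So the stabilizer of such a line $L_1$ is isomorphic to $\SO(V_2)$ and acts on $L_1$ as on $V_2$.
It has two orbits on the points of $L_1$, one for each square class, with stabilizer $\{\pm1\}$.
Finally $T\leq\SO(V_3)$ fixes $x_+$ and acts freely on the orbit of $L_1$.
\end{proof}

\begin{theorem}\label{mainC}
For every odd $q$ there is a building of type $\tilde{C}_2$ whose special vertices have link $Q(4,q)$ and which admits a type preserving lattice
with four orbits on chambers. The building is exotic if $q\geq 5$.
\end{theorem}

\begin{proof}
Let $Y$ have vertices $v,v'$ of types $0,2$ and $d_0,d_1$ of type $1$. Join $v$ to $v'$ by three edges named $x_0,x_+,x_-$,
and join each $d_m$ to $v$ and to $v'$. For each of the four flags $(x,L_m)$ of Lemma \ref{quadrangle} attach a triangle with base $x$ and apex $d_m$.
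At both $v$ and $v'$ we take the action of $G$ on $Q(4,q)$, where the edge to $d_m$ is represented by $L_m$.
The groups of the edges and triangles are the stabilizers in Lemma \ref{quadrangle}.
All maps between these groups are inclusions, with one exception:
for the triangle $\tau=(x_+,L_0)$, the maps from $G_\tau=T$ to $G_{v'}$ and to $G_{v'd_0}$ are the inversion $\iota$.
Condition (4) at $v$ and $v'$ holds with $g=1$, except for $v'\subset x_+\subset\tau$,
where we take a reflection in the stabilizer $N(z)$ of $x_+$.

At $d_0$ let $\PGL_2(q)$ act on the complete bipartite graph on two copies of $\mathbb{P}^1(F)$.
The edges to $v$ and to $v'$ are represented by the point $\infty$ in the first and in the second copy, with stabilizer $A$.
The two orbits of flags are represented by $(\infty,\infty)$ and $(\infty,0)$, with stabilizers $A$ and $T$.
All maps into $G_{d_0}$ are inclusions. Condition (4) holds with $g=1$, except for $d_0\subset v'd_0\subset\tau$.
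There we take $g=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, which interchanges $0$ and $\infty$ and inverts $T$.

For $d_1$ put $h:=q+1$ and
$$G_{d_1}:=\{(s,t)\in(\Z/2h\Z)^2 \mid s\equiv t \bmod 2\}\,/\,\langle(h,h)\rangle .$$
This group acts on the complete bipartite graph on two copies of $\Z/h\Z$, by adding $s$ in the first and $t$ in the second copy.
It is transitive on each copy, and the stabilizers $\langle(0,2)\rangle$ and $\langle(2,0)\rangle$ are cyclic of order $q+1$.
As $h$ is even, there are two orbits on flags, both with stabilizer of order $2$.
Choose any isomorphisms from the two edge groups $C_{q+1}$ onto these stabilizers.
Condition (4) holds because $G_{d_1}$ is abelian and a cyclic group has only one involution.

Proposition \ref{glue} now gives the building and the lattice. A generator $t$ of $G_\tau=T$ acts as $t$ at $v$ and as $t^{-1}$ at $v'$,
in both cases at the flag $(x_+,L_0)$. Its multiplier on the lines through $x_+$ generates $F^*$ by Lemma \ref{quadrangle}.
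So Lemma \ref{exotic} applies.
\end{proof}

\subsection{Payne quadrangles}

In this subsection $q\geq 3$ is any prime power. Let $E:=F^2\times F$ with the multiplication
$(x,a)(y,b)=(x+y,a+b+\det(x,y))$. The left cosets of $0\times F$ and of the $q+1$ subgroups $Fx\times 0$ ($x\neq0$) are the lines of a
generalized quadrangle of order $(q-1,q+1)$ with point set $E$. This is the Payne derivative of the symplectic quadrangle \cite[3.1.4]{PT}.
Essert \cite{Essert} glued two copies of $E$ to obtain a lattice with $q+2$ orbits on chambers.
We observe that his construction is equivariant under $\GL_2(q)$, which acts on $E$ by $g(x,a)=(gx,\det(g)a)$.

\begin{prop}\label{payne}
For every prime power $q\geq 3$ there is a building of type $\tilde{C}_2$ whose special vertices have the above quadrangle as link
and which admits a type preserving lattice with two orbits on chambers.
\end{prop}

\begin{proof}
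The group $E\rtimes\GL_2(q)$ acts faithfully. It is transitive on points, with stabilizer $\GL_2(q)$.
The lines $R_0:=Fe_1\times 0$ and $R_1:=0\times F$ through $1$ represent the orbits on lines and on flags.
With $S_0:=B$ and $S_1:=\GL_2(q)$, the line $R_m$ has stabilizer $R_m\rtimes S_m$ and the flag $(1,R_m)$ has stabilizer $S_m$.
Let $Y$ consist of two triangles $vv'd_0$ and $vv'd_1$ with a common edge $vv'$. Take this action at $v$ and at $v'$.
At $d_m$ take $(R_m\times R_m)\rtimes S_m$, acting on the complete bipartite graph on two copies of $R_m$.
This action is flag transitive, with vertex stabilizers $R_m\rtimes S_m$ and flag stabilizer $S_m$.
So the natural inclusions form a gluing datum with all $g=1$.
\end{proof}

\section{Buildings with projective edges}

The buildings $\calB_q$ with $q\geq5$ have edges that are not projective. In prime order this cannot be avoided.

\begin{theorem}\label{finite}
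For every $c$ there is a constant $p_0$ with the following property. Let $p>p_0$ be a prime and let $\calB$ be a building of type $\tilde{A}_2$
with links $\PG(2,p)$, all of whose edges are projective. Then every lattice on $\calB$ has more than $c$ orbits on chambers.
\end{theorem}

Suppose that $\Gamma$ has at most $c$ orbits and that $p$ is large in terms of $c$.
After replacing $c$ by $6c$ we may assume that $\Gamma$ preserves types.
For a vertex $v$ let $L_v\leq\PGL_3(p)$ be the group induced by $\Gamma_v$ on the link.
For an edge $\eps$ let $L_\eps\leq\PGL_2(p)$ be the group induced by $\Gamma_\eps$ on $\Ch(\eps)$.
These groups have at most $c$ orbits on the chambers at $v$ and at $\eps$, so
$$|L_v|\geq p^3/c \quad\mbox{ and }\quad |L_\eps|\geq p/c .$$
We use the classical lists of subgroups \cite{Dickson}, \cite{Mitchell}, \cite{Bloom} in the following form, valid for large $p$.
\begin{itemize}
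\item[(D)] A subgroup of $\PGL_2(p)$ contains $\PSL_2(p)$, or fixes a point, or is cyclic or dihedral of order prime to $p$, or has order at most $60$.
\item[(M)] A subgroup of $\PGL_3(p)$ of order greater than $6p^2$ contains $\PSL_3(p)$, or preserves a conic and contains $\PSL_2(p)$,
or fixes a point or a line.
\end{itemize}

\subsection{Multipliers along strips}

Since the edges are projective and $p$ is prime, the multiplier at $(C,\eps)$ is the same from both ends.
It is a homomorphism $\mu_{C,\eps}\colon\Gamma_C\to\F_p^*$.
We call $(C,\eps)$ \emph{unipotent} if $\Gamma_C$ induces a non-trivial translation on $\Ch(\eps)\setminus\{C\}$.

Let $H\leq\Gamma_C$ have order prime to $p$. At each edge of $C$ the group $H$ fixes a further chamber, and this chamber is unique if
the multiplier is non-trivial on $H$. Let $(\alpha,\beta,\gamma)$ be the restrictions to $H$ of the multipliers at the three edges of $C$.
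If $C'\neq C$ is an $H$-fixed chamber at the first edge, then its multipliers at the edges of the same types are
\begin{equation}\label{reflect}
(\alpha^{-1},\ \alpha\beta,\ \alpha\gamma).
\end{equation}
Indeed $H$ is diagonalizable on the link of each end of that edge, and $\diag(t_1,t_2,t_3)$ has the multipliers $t_1/t_2$ and $t_2/t_3$
at the standard flag. In particular $\delta:=\alpha\beta\gamma$ is the same at $C$ and at $C'$.

By \eqref{reflect} and the connectedness of $\calB$, an element of order prime to $p$ with three trivial multipliers is the identity.
So $\Gamma_C$ has a normal Sylow $p$-subgroup $Q_C$, and $\Gamma_C/Q_C$ embeds into $(\F_p^*)^3$.

From now on let $H$ have the largest order among all subgroups of $\Gamma$ that fix a chamber and have order prime to $p$.
Then $H$ is a complement of $Q_C$ in $\Gamma_C$ for every chamber $C$ that it fixes.
Complements are conjugate, so two $H$-fixed chambers in the same $\Gamma$-orbit lie in the same orbit of the normalizer $N_\Gamma(H)$.
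Thus the centralizer of $H$ has finitely many orbits on the $H$-fixed chambers.

A \emph{strip} is a gallery $(C_n)_{n\in\Z}$ such that any three consecutive edges $\eps_n:=C_{n-1}\cap C_n$ have different types.
If $H$ fixes the strip and $x_n:=\mu_{C_n,\eps_n}|_H$, then \eqref{reflect} gives
\begin{equation}\label{recursion}
\mu_{C_{n-1},\eps_n}|_H=x_n^{-1} \quad\mbox{ and }\quad x_{n+2}=x_n\delta^{-1}.
\end{equation}

\begin{lemma}\label{drift}
If $H$ fixes $C$ and $(C,\eps)$ is unipotent, then $\alpha:=\mu_{C,\eps}|_H$ has order at most $K:=108c$.
\end{lemma}

\begin{proof}
Let $\beta,\gamma$ be the other two multipliers at $C$. We first show that $\alpha^6\in\langle\delta\rangle$. Suppose not.
As $\alpha\beta\gamma=\delta$, one of $\beta,\gamma$, say $\beta$, is congruent neither to $1$ nor to $\alpha$ modulo $\langle\delta\rangle$.
Take an $H$-fixed strip with $C_1=C$, $\eps_1=\eps$ and $x_2=\beta^{-1}$.
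By \eqref{recursion} every $x_n$ is congruent to $\alpha$ or to $\beta^{-1}$. Hence $x_n\neq 1$ and $x_n^{-1}\neq\alpha$ for all $n$.

Let $m_n$ be the multiplicity of the character $\alpha$ among the composition factors of the $H$-group $Q_{C_n}$.
The groups $Q_{C_{n-1}}$ and $Q_{C_n}$ have the same kernel on $\Ch(\eps_n)$, namely the Sylow $p$-subgroup of the kernel of $\Gamma_{\eps_n}$.
The two quotients have order $1$ or $p$, and $H$ acts on them by $x_n^{-1}$ and by $x_n$, respectively.
So $m_n\geq m_{n-1}$ for all $n$, and $m_1>m_0$ because $(C,\eps)$ is unipotent.
On the other hand, some element of $\Gamma$ centralizing $H$ maps $C_i$ to $C_j$ with $i<j$ and $i\equiv j \bmod 3$.
Since all $x_n\neq 1$, each chamber of the strip determines its neighbours. So this element shifts the whole strip, and $(m_n)$ is periodic.
This is a contradiction.

Now take any $H$-fixed strip with $C_1=C$ and $\eps_1=\eps$. Among $C_1,C_7,\ldots,C_{1+6c}$ there are two chambers $C_i$ and $C_{i+6k}$,
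with $1\leq k\leq c$, in the same orbit of $N_\Gamma(H)$. The resulting automorphism of the character group of $H$ fixes $\delta$ and maps $x_i$ to $x_i\delta^{-3k}$.
It fixes $x_i^6$, because $x_i^6\in\langle\delta\rangle$. Hence $\delta^{18k}=1$ and $\alpha^{108k}=1$.
\end{proof}

\begin{lemma}\label{smalltorus}
We have $|H|\leq K^6$.
\end{lemma}

\begin{proof}
Otherwise some multiplier at an $H$-fixed chamber has order greater than $K^2$ on $H$. Let $v$ be a vertex of the corresponding edge.
The image $\overline{H}\leq L_v$ is diagonalizable, and at most one of its three roots $t_1/t_2$, $t_2/t_3$, $t_1/t_3$ has order at most $K$.

Let $C$ be any $H$-fixed chamber at $v$ and let $\overline{Q}$ be the image of $Q_C$ in $L_v$.
Join $C$ to an opposite chamber of the link by an $H$-fixed gallery of length $3$.
Up to inversion, the multipliers at its three inner edges are the three roots.
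Filter $\overline{Q}$ by the stabilizers of the initial parts of this gallery. The last term is trivial, and every non-trivial step gives a unipotent pair.
By Lemma \ref{drift} we get $|\overline{Q}|\leq p$, and if equality holds then one root has order at most $K$, so $|\overline{H}|\leq Kp$.
In any case the stabilizer of $C$ in $L_v$ has order at most $Kp^2$.

We go through the cases in (M). The last bound shows that $L_v$ does not contain $\PSL_3(p)$.
If $L_v$ preserves a conic and contains $\PSL_2(p)$, then $\overline{H}$ lies in a split torus and fixes a flag $(n,n^\perp)$.
This flag is unipotent at both of its edges, so two roots have order at most $K$, which is false.

So $\Gamma_v$ fixes an edge $\eps$ at $v$. Every $H$-fixed chamber $C\in\Ch(\eps)$ has an $L_\eps$-orbit of length at least $p/(cK)>60$.
In particular $L_\eps$ fixes no chamber. If $L_\eps$ contains $\PSL_2(p)$, then $(C,\eps)$ is unipotent and
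$\mu_{C,\eps}(H)=\mu_{C,\eps}(\Gamma_C)$ has order at least $(p-1)/2$, contrary to Lemma \ref{drift}.
By (D) the group $L_\eps$ is therefore cyclic or dihedral of order prime to $p$, and the stabilizer of $C$ in it has order at most $2$.
So the root at $(C,\eps)$ is the one of small order, and $(C,\eps)$ is not unipotent.
Using a gallery that starts through $\eps$ we find $\overline{Q}=1$. Hence $|L_v|\leq (p+1)|\overline{H}|\leq 2p(p+1)$, which is too small.
\end{proof}

\subsection{Proof of Theorem \ref{finite}}

By Lemma \ref{smalltorus} we have $[\Gamma_C:Q_C]\leq K^6$ for all chambers $C$. This excludes the first two cases of (M),
so every $\Gamma_v$ fixes an edge at $v$. It also shows that no $L_\eps$ contains $\PSL_2(p)$. Hence there are two kinds of edges.
If $p$ divides $|L_\eps|$, then $\Gamma_\eps$ fixes exactly one chamber $C\in\Ch(\eps)$, and we say that $\eps$ \emph{points to} $C$.
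In this case $\Gamma_C$ is strictly larger than the stabilizers of the other chambers at $\eps$.
If $p$ does not divide $|L_\eps|$, then $\Gamma_\eps$ fixes no chamber at $\eps$, since $|L_\eps|\geq p/c$. We call such an edge \emph{neutral}.
A chamber $C$ is \emph{high} at its edge $\eps$ if $\eps$ points to $C$ or is neutral.

Suppose that $C$ is high at its two edges $\eps,\sigma$ through a vertex $v$. Let $f$ be a vertex of the link that is fixed by $\Gamma_v$.
If $f\neq\eps,\sigma$, then one of $\eps,\sigma$ is joined to $f$ by a unique shortest path that avoids $C$.
Its stabilizer fixes the first chamber of this path, which is impossible. So $\Gamma_v$ fixes one of $\eps,\sigma$, and the other one points to $C$.
Moreover,
\begin{equation}\label{star}
\mbox{if $\eps$ points to $C$, then $\Gamma_v$ fixes $\sigma$.}
\end{equation}
Indeed, if $\Gamma_v$ fixes $\eps$, then it fixes $C$ and hence $\sigma$.

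Let $C_0$ be a chamber with $|\Gamma_{C_0}|$ maximal. It is high at all three edges, so one of them, $\eps_1$, points to $C_0$.
Extend this to a strip $(C_n)$ and let $\sigma_n$ be the edge of $C_n$ other than $\eps_n$ and $\eps_{n+1}$.
For every $n$ the edges $\sigma_n,\eps_{n+1},\eps_{n+2},\sigma_{n+2}$ have a common vertex $v_n$ and form a path in its link.
We claim that for all $n\geq 0$ the edge $\eps_{n+1}$ points to $C_n$ and $C_n$ is high at $\sigma_n$.

This holds for $n=0$. By \eqref{star} the group $\Gamma_{v_{-1}}$ fixes $\eps_0$, so $\sigma_1$ points to $C_1$.
It now suffices to deduce from the claim for $n$ that $\eps_{n+2}$ points to $C_{n+1}$ and that $C_{n+2}$ is high at $\sigma_{n+2}$.
By \eqref{star} the group $\Gamma_{v_n}$ fixes $\sigma_n$. Paths of length $2$ in the link are determined by their ends,
so $\eps_{n+2}$ points to $C_{n+1}$.
If $\sigma_n$ points to $C_n$, then $\Gamma_{v_n}$ also fixes $\eps_{n+1}$, so $\sigma_{n+2}$ points to $C_{n+2}$.
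If $\sigma_n$ is neutral, then the projection between the opposite edges $\sigma_{n+2}$ and $\sigma_n$ embeds $L_{\sigma_{n+2}}$ into $L_{\sigma_n}$,
so $\sigma_{n+2}$ is neutral. This proves the claim.

It follows that $|\Gamma_{C_0}|>|\Gamma_{C_1}|>|\Gamma_{C_2}|>\ldots$, which is absurd. \qed

\section{The families with a bounded number of chamber orbits}\label{sectable}

Table \ref{table1} lists the lattices constructed above. The column ``link'' gives the link of the special vertices.
The last row is the extension of Essert's lattice by $\GL_2(q)$.

\begin{table}[ht]
\caption{Infinite families of lattices with few chamber orbits}\label{table1}
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{|c|c|c|c|c|c|}\hline
type & $q$ & link & orbits & covolume & ref \\ \hline
$\tilde{A}_2$ & odd & $\PG(2,q)$ & $26$ & $\frac{2(q^2+q+1)}{(q-1)^2}$ & \ref{mainA} (a) \\ \hline
$\tilde{A}_2$ & odd & $\PG(2,q)$ & $5$ & $\leq\frac{q^2+q+1}{3(q-1)^2}$ & \ref{mainA} (b) \\ \hline
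$\tilde{C}_2$ & odd & $Q(4,q)$ & $4$ & $\frac{q^2+1}{q(q-1)}$ & \ref{mainC} \\ \hline
$\tilde{C}_2$ & $\geq 3$ & order $(q-1,q+1)$ & $2$ & $\frac{q+2}{q(q-1)^2(q+1)}$ & \ref{payne} \\ \hline
\end{tabular}
\end{table}

We do not know whether such a family exists in type $\tilde{G}_2$, or in type $\tilde{A}_2$ with $q$ even,
nor whether five is the least possible number of orbits for an infinite family of type $\tilde{A}_2$.
Theorem \ref{finite} is proved only for prime order. For a proper prime power the multipliers are defined only up to
field automorphisms, and the recursion \eqref{recursion} need not hold.

\end{document}
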